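\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\thalf}{\tfrac{1}{2}}
\newcommand{\intt}{\int_{-\infty}^{\infty}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sech}{sech}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{The mass of a Maass form on the vertical geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Young has conjectured that an even Hecke--Maass cusp form of large eigenvalue equidistributes along the imaginary axis, with twice the density that it has on the surface. We prove this asymptotic unconditionally for all even dihedral Maass forms of a fixed squarefree level, and for the even forms of level one with at most $O(X^\epsilon)$ exceptions of spectral parameter up to $X$. The main new estimate is for the mean square of $L(\frac12+it,u)$ in the range where the conductor drops.
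\end{abstract}

\maketitle

\section{Introduction}

Quantum unique ergodicity describes how the mass of an eigenfunction is spread over a surface. We ask whether this description survives on a single curve. Fix a positive squarefree integer $D\equiv1\bmod 4$. Let $\chi_D$ be the primitive real character modulo $D$, which is trivial if $D=1$, and let $V$ be the area of $\Gamma_0(D)\backslash\mathbb H$ for the measure $d\mu=y^{-2}dxdy$. Let $u$ be an even Hecke--Maass newform of level $D$, nebentypus $\chi_D$ and Laplacian eigenvalue $\frac14+T^2$, normalized by
\begin{align}
\int_{\Gamma_0(D)\backslash\mathbb H}|u(z)|^2\,d\mu(z)=1.
\end{align}
By the work of Lindenstrauss \cite{lin} and Soundararajan \cite{sou}, the measure $|u|^2d\mu$ tends to $V^{-1}d\mu$ as $T\to\infty$. Young \cite[Conjecture 1.1]{you} conjectured that for fixed $0<y_1<y_2$,
\begin{align}
\label{conj}\int_{y_1}^{y_2}|u(iy)|^2\,\frac{dy}{y}\longrightarrow\frac2V\log\frac{y_2}{y_1}.
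\end{align}
(He states this for $D=1$, in an equivalent form with smooth weights.) The factor $2$ appears because the imaginary axis is a line of symmetry of $u$.

Young proved the analogue of (\ref{conj}) for Eisenstein series. For cusp forms of level one, Ghosh, Reznikov and Sarnak \cite{grs} bounded the left side by $T^\epsilon$, and the work of Jang and Jung \cite{jj} bounds it below by a positive constant. Recently Sun and Zhang proved (\ref{conj}) for a density one set of forms by computing a variance \cite{sz1}. They also proved it for all forms, with a power saving for smooth weights, on the generalized Lindel\"of hypothesis \cite{sz2}; that paper records an earlier conditional approach of Humphries. To our knowledge, (\ref{conj}) has not been established for any explicit infinite sequence of Maass cusp forms.

By Mellin inversion, the mass of $u$ on the axis is governed by the integral
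\begin{align}
\label{moment}\frac1{L(1,\ad u)}\int_{-T}^{T}\frac{|L(\thalf+it,u)|^2}{N(t)}\,dt,\qquad N(t)=(1+|t+T|)^{\frac12}(1+|t-T|)^{\frac12}.
\end{align}
For small $\delta>0$ we distinguish the transverse range
\begin{align}
\label{transverse}|t|\le T-T^{1-\delta},
\end{align}
which corresponds to waves that cross the axis, and the glancing range
\begin{align}
\label{glancing}\big||t|-T\big|\ll T^{1-\delta},
\end{align}
which corresponds to waves that run almost along it. The main term comes from (\ref{transverse}), but the obstacle is (\ref{glancing}). The restriction theorem of Christianson, Toth and Zelditch \cite{ctz} gives no control there, since it weights $u(iy)$ by a factor that vanishes at glancing. The mean value theorem for Dirichlet polynomials bounds each of the roughly $\log T$ dyadic parts of (\ref{glancing}) at best by a constant, which is the size of the main term. We show how to pass this barrier.

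\begin{theorem}\label{dihedral}
Let $D>1$ and $x_0\in\{0,\frac12\}$, and fix a compact interval $\mathcal I\subset(0,\infty)$. For every even dihedral newform $u$ of level $D$ and nebentypus $\chi_D$ with $T\ge2$, and every $[y_1,y_2]\subset\mathcal I$, we have
\begin{align}
\int_{y_1}^{y_2}|u(x_0+iy)|^2\,\frac{dy}{y}=\frac2V\log\frac{y_2}{y_1}+O_{D,\mathcal I,\epsilon}\big((\log T)^{-\frac13+\epsilon}\big).
\end{align}
\end{theorem}

\begin{theorem}\label{levelone}
Let $D=1$ and $\epsilon>0$. There is an exceptional set of forms, having $O_\epsilon(X^\epsilon)$ members with $T\le X$, such that every even $u$ outside it satisfies
\begin{align}
\int_{y_1}^{y_2}|u(x_0+iy)|^2\,\frac{dy}{y}=\frac6\pi\log\frac{y_2}{y_1}+O_{\mathcal I,\epsilon}\big((\log T)^{-1+\epsilon}\big)
\end{align}
for all $x_0$, $\mathcal I$ and $[y_1,y_2]$ as in Theorem \ref{dihedral}.
\end{theorem}

\noindent There are about $X^2$ even forms with $T\le X$. When $D>1$ only about $X$ of them are dihedral, so a density one result says nothing about these. The unit semicircle is $\mathrm{SL}_2(\mathbb Z)$-equivalent to the line $\Re z=\frac12$, so Theorem \ref{levelone} covers every line of symmetry of the modular surface. Both theorems allow segments which shrink like a negative power of $\log T$. They are deduced from the following criterion.

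\begin{theorem}\label{criterion}
Fix $0<\eta<\frac1{10}$ and $0<\theta<1$. Let $u$ run over a family of even newforms of level $D$ and nebentypus $\chi_D$ with the following two properties.
\begin{enumerate}
\item[(A)] For every compact $\mathcal K\subset\mathbb H$ and every smooth $F$ supported in $\mathcal K$,
\begin{align*}
\int_{\mathbb H}F|u|^2\,d\mu=\frac1V\int_{\mathbb H}F\,d\mu+O_{\mathcal K}\big(T^{-\eta}\|F\|_{C^1}\big).
\end{align*}
\item[(B)] We have $L(s,\ad u)\neq0$ for $\Re s\ge1-(\log T)^{-\theta}$ and $|\Im s|\le(\log T)^2$.
\end{enumerate}
Then for $x_0$, $\mathcal I$ and $[y_1,y_2]$ as in Theorem \ref{dihedral},
\begin{align}
\label{mainline}\int_{y_1}^{y_2}|u(x_0+iy)|^2\,\frac{dy}{y}=\frac2V\log\frac{y_2}{y_1}+O\big((\log T)^{\theta-1+\epsilon}\big).
\end{align}
\end{theorem}

Thus an arbitrarily small power saving on the surface, together with a zero-free region slightly wider than the classical one, can replace the Lindel\"of hypothesis. For dihedral forms, (A) follows from a theorem of Humphries and Khan \cite{hk} and (B) from one of Coleman \cite{col}. For level one, both follow outside a very sparse set from work of Humphries and Thorner \cite{ht}.

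We do not prove (\ref{conj}) for every form of level one. In that generality (B) is open, and equidistribution on the surface is known only with a logarithmic saving, by very recent work of Huang \cite{hua2}, Thorner \cite{tho} and Zenz \cite{zen}. Our bound for the glancing range, Proposition \ref{glance}, does hold for every form, and does not need the Ramanujan conjecture. Its proof adapts ideas of Hal\'asz \cite{hal} and of Matom\"aki and Radziwi\l\l\ \cite{mr} on multiplicative functions, and combines them with the subconvex bound of Michel and Venkatesh \cite{mv}.

\section{Sketch}

Here is an outline of the argument, in which we ignore factors of size $(\log T)^\epsilon$.

Use coordinates $(v,r)$, where $v$ is arclength along the geodesic and $r$ is the signed distance from it. Separation of variables gives
\begin{align}
(\cosh r)^{\frac12}u=\frac1{2\pi}\intt U(t)w_t(r)e^{-itv}\,dt,
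\end{align}
where $|U(t)|^2$ is essentially the integrand of (\ref{moment}), including the normalizing factor, and $w_t$ is an even solution of a differential equation with $w_t(0)=1$. In the transverse range $w_t(r)$ behaves like a cosine. Its square is $1$ on the geodesic, and has average $\frac12$ across a thin adjacent strip. So the mass on the geodesic is twice the mean mass in the strip, up to an error from the glancing range. The width of the strip is a very small negative power of $T$, and (A) evaluates its mass.

Now let $|t-T|\asymp H$, where $H\le T^{1-\delta}$. The approximate functional equation has length $N=(TH)^{\frac12}$, which is much larger than $H$, and we must bound
\begin{align}
\label{sketch1}\int_{|t-T|\asymp H}\Big|\sum_{n\asymp N}\frac{\lambda(n)}{n^{1+it}}\Big|^2dt,
\end{align}
where $\lambda(n)$ are the Hecke eigenvalues. The mean value theorem gives about $L(1,\ad u)$. We write $n=ab$ instead, where $a$ is composed of small primes and $b$ of large ones. The sum over $a$ is close to an Euler product on the line $\Re s=1$. This has size about $1$, except on a set of $t$ so small that any subconvex bound disposes of it. The sum over $b$ is supported on a set of density about $1/\log T$. Each of these two facts saves a logarithm, and (\ref{sketch1}) is at most about $(\log T)^{-2}$ on average over the dyadic values of $H$. The glancing range therefore contributes about
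\begin{align}
\frac1{L(1,\ad u)\log T},
\end{align}
which tends to zero by (B).

\section{Preliminaries}

\subsection*{Convention} We take $T$ to be large. The letter $\epsilon$ stands for an arbitrarily small positive constant, whose value may change from line to line. Implied constants may depend on $\epsilon$, $D$, $\mathcal I$, $\eta$, $\theta$ and the constants in (A). The hypotheses (A) and (B) are used only where we say so. We put
\begin{align}
\label{params}\delta=\frac{\eta}{20},\qquad \Delta=T^{1-\delta},\qquad \kappa=T^{-5\delta},\qquad \LL=L(1,\ad u).
\end{align}

\subsection{$L$-functions}
We have the Fourier expansion
\begin{align}
\label{fourier}u(x+iy)=\rho\sqrt y\sum_{n\ge1}\lambda(n)K_{iT}(2\pi ny)\cos(2\pi nx),\qquad|\rho|^2\asymp\frac{e^{\pi T}}{\LL},
\end{align}
where the size of $\rho$ comes from the Rankin--Selberg method. For $\Re s>1$,
\begin{align}
L(s,u)=\sum_{n\ge1}\frac{\lambda(n)}{n^s}=\prod_p\Big(1-\frac{\lambda(p)}{p^s}+\frac{\chi_D(p)}{p^{2s}}\Big)^{-1}.
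\end{align}
The Satake parameters at $p$ have modulus at most $p^{7/64}$, by Kim and Sarnak \cite{ks}. Consequently the proper prime powers contribute $O(1)$ to the logarithm of every Euler product near $\Re s=1$ that we meet, and we will use this without comment. The gamma factor is
\begin{align}
\gamma(s)=\pi^{-s}\Gamma\Big(\frac{s+iT}2\Big)\Gamma\Big(\frac{s-iT}2\Big),
\end{align}
and Stirling's formula gives, for all real $t$,
\begin{align}
\label{stirling}|\gamma(\thalf+it)|^2\asymp N(t)^{-1}e^{-\pi T-\pi(|t|-T)_+},
\end{align}
where $x_+=\max(x,0)$.

The function $L(s,\ad u)$ is entire, of degree $3$ and analytic conductor $\asymp T^2$. Its coefficient at a prime $p\nmid D$ is $|\lambda(p)|^2-1$. It belongs to a cusp form on $\mathrm{GL}(3)$ unless $u$ is dihedral \cite{gj}. If $u$ is the dihedral form attached to a Gr\"ossencharacter $\xi$ of $\mathbb Q(\sqrt D)$, then $|\lambda(p)|\le2$ and
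\begin{align}
\label{factor}L(s,\ad u)=L(s,\chi_D)L(s,\xi^2).
\end{align}

\subsection{Sums over primes}
Put
\begin{align}
S(x)=\sum_{p\le x}\frac{|\lambda(p)|^2}p.
\end{align}
In place of the Ramanujan conjecture we use the bound
\begin{align}
\label{fourth}\sum_{p\le T^2}\frac{|\lambda(p)|^4\log p}p\ll\log T.
\end{align}
This is clear if $u$ is dihedral. Otherwise we apply \cite[Lemma 2.3]{st} to $\pi=\ad u$. That lemma bounds the series $-\frac{L'}L(1+\sigma,\pi\times\tilde\pi)$, whose coefficients are nonnegative, by $\sigma^{-1}+O(\log T)$, and we take $\sigma=1/\log T$. By the Cauchy--Schwarz inequality it follows that for $2\le x\le x'\le T^2$,
\begin{align}
\label{cs1}\sum_{p\le x}\frac{|\lambda(p)|^2\log p}p&\ll(\log T\log x)^{\frac12},\\
\label{cs2}S(x')-S(x)&\ll\Big(\frac{\log T}{\log x}\Big)^{\frac12}\Big(1+\log\frac{\log x'}{\log x}\Big)^{\frac12}.
\end{align}
In particular,
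\begin{align}
\label{rs}\sum_{n\le T^2}\frac{|\lambda(n)|^2}n\ll e^{S(T^2)}\ll e^{S(T)}.
\end{align}

\begin{lemma}\label{euler}
Assume \textup{(B)}. Then $e^{S(x)}\ll\LL\log x$ for $\exp((\log T)^{\theta+\epsilon})\le x\le T$.
\end{lemma}

\begin{proof}
Let $\sigma_0=(\log T)^{-\theta}$. By (B) and the partial fraction expansion \cite[Proposition 5.7]{ik}, the logarithmic derivative of $L(s,\ad u)$ is $O((\log T)^2)$ in the rectangle $1-\frac{\sigma_0}2\le\Re s\le2$, $|\Im s|\le\frac12(\log T)^2$. Integrating from $\Re s=2$ gives the same bound for $\log L(s,\ad u)$. We have
\begin{align}
\sum_p\frac{|\lambda(p)|^2-1}pe^{-p/x^2}+O(1)=\frac1{2\pi i}\int_{(1)}\log L(1+s,\ad u)\Gamma(s)x^{2s}\,ds.
\end{align}
Move the part of the contour with $|\Im s|\le\frac12(\log T)^2$ to $\Re s=-\frac{\sigma_0}2$. The pole at $s=0$ gives $\log\LL$, and the new segment gives $O((\log T)^3x^{-\sigma_0})=O(1)$. The rest of the contour is negligible by the decay of $\Gamma(s)$. Hence
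\begin{align}
\sum_p\frac{|\lambda(p)|^2}pe^{-p/x^2}=\log\LL+\log\log x+O(1).
\end{align}
The left side is at least $S(x)-x^{-2}\sum_{p\le x}|\lambda(p)|^2=S(x)+O(1)$.
\end{proof}

\subsection{Dirichlet polynomials}
For any interval $I$ and any finitely supported sequence $c_n$, we have \cite{mova}
\begin{align}
\label{mvt}\int_I\Big|\sum_nc_nn^{-it}\Big|^2dt\ll\sum_n(|I|+n)|c_n|^2.
\end{align}
If $\mathcal T\subset[-3T,3T]$ is a set of points at mutual distance at least $1$, and $M\ge2$, then \cite[Theorem 9.4]{ik}
\begin{align}
\label{discrete}\sum_{t\in\mathcal T}\Big|\sum_{n\le M}c_nn^{-it}\Big|^2\ll(T+M)\log M\sum_{n\le M}|c_n|^2.
\end{align}
We also need a familiar refinement of (\ref{mvt}) for sifted sequences.

\begin{lemma}\label{sifted}
Let $K\ge1$ and $Q\ge2$. Suppose that $c_n$ is supported on finitely many integers $n\ge KQ^3$ having no prime factor $p\le Q$. If $|I|\le2K$, then
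\begin{align}
\int_I\Big|\sum_nc_nn^{-it}\Big|^2dt\ll\frac1{\log Q}\sum_nn|c_n|^2.
\end{align}
\end{lemma}

\begin{proof}
By Gallagher's inequality \cite[Theorem 1]{gal}, the left side is
\begin{align}
\ll K^2\int_0^\infty\Big(\sum_{x<n\le xe^{1/K}}|c_n|\Big)^2\frac{dx}x.
\end{align}
When the inner sum is nonzero, its range has length $\asymp x/K\gg Q^3$. By the upper bound sieve it then has $O(x/(K\log Q))$ nonzero terms. Now apply the Cauchy--Schwarz inequality and integrate over $x$.
\end{proof}

\subsection{Approximate functional equation}
By \cite[Theorem 5.3]{ik},
\begin{align}
\label{afe}|L(\thalf+it,u)|\le2\Big|\sum_{n\ge1}\frac{\lambda(n)}{n^{\frac12+it}}W_t(n)\Big|,\qquad W_t(n)=\frac1{2\pi i}\int_{(\sigma)}\Big(\frac{\sqrt D}n\Big)^s\,\frac{\gamma(\frac12+it+s)}{\gamma(\frac12+it)}e^{s^2}\frac{ds}s
\end{align}
for any $\sigma>0$. For $s=\sigma+i\tau$, Stirling's formula bounds the ratio of gamma factors by $O_\sigma(N(t)^\sigma e^{2|\tau|})$. Let $|t|\le2T$, so that $T^{\frac12}\ll N(t)\ll T$. Taking $\sigma$ large shows that the terms with $n>N(t)T^\epsilon$ contribute $O(T^{-100})$ in absolute value. Moreover, for any finite set $\mathcal N$ of positive integers and any fixed $\sigma>0$,
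\begin{align}
\label{piece}\Big|\sum_{n\in\mathcal N}\frac{\lambda(n)}{n^{\frac12+it}}W_t(n)\Big|^2\ll N(t)^{2\sigma}\intt\Big|\sum_{n\in\mathcal N}\frac{\lambda(n)}{n^{\frac12+\sigma+it+i\tau}}\Big|^2e^{-\tau^2/2}\,d\tau.
\end{align}
In the range $1+||t|-T|\asymp H$ we have $N(t)\asymp(TH)^{\frac12}\gg H$. We apply (\ref{piece}) with $\sigma=\epsilon$, then (\ref{mvt}) and (\ref{rs}), and sum over dyadic $H$. As in \cite{grs}, this gives the crude bound
\begin{align}
\label{crude}\int_{-2T}^{2T}\frac{|L(\thalf+it,u)|^2}{N(t)}\,dt\ll T^\epsilon e^{S(T)}.
\end{align}

\subsection{Subconvexity}
Michel and Venkatesh \cite[Theorem 1.1]{mv} prove a subconvex bound for $\mathrm{GL}(2)$ which is uniform in the analytic conductor. The twist of $u$ by $|\cdot|^{it}$ has conductor $\asymp N(t)^2$. Hence there is an absolute constant $\beta>0$ such that, for all real $t$,
\begin{align}
\label{subconvex}\frac{|L(\thalf+it,u)|^2}{N(t)}\ll N(t)^{-4\beta}\ll T^{-2\beta}.
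\end{align}

\subsection{The Liouville--Green approximation}
We use the following classical estimate.

\begin{lemma}\label{lg}
Let $w\not\equiv0$ be a real solution of $w''+qw=0$ on an interval where $q$ is smooth and positive. Suppose that on this interval
\begin{align}
\mathcal E=\int\Big(\frac{|q''|}{q^{3/2}}+\frac{(q')^2}{q^{5/2}}\Big)dr\ll1.
\end{align}
Put $Z=q^{\frac14}w+iq^{-\frac12}(q^{\frac14}w)'$. Then for any two points $r_0,r$ of the interval,
\begin{align}
Z(r)=Z(r_0)\exp\Big(-i\int_{r_0}^r\sqrt q\Big)\big(1+O(\mathcal E)\big).
\end{align}
\end{lemma}

\begin{proof}
In the variable $\phi=\int_{r_0}^r\sqrt q$, the function $g=q^{\frac14}w$ satisfies $g_{\phi\phi}+(1+E)g=0$, where $E=\frac5{16}(q')^2q^{-3}-\frac14q''q^{-2}$. We have $Z=g+ig_\phi\neq0$ and $Z_\phi=-iZ-iEg$. Since $|g|\le|Z|$, the logarithmic derivative of $e^{i\phi}Z$ is at most $|E|$ in modulus, and $\int|E|\,d\phi\ll\mathcal E$.
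\end{proof}

\subsection{Test functions}\label{test}
Lengthen or shorten the interval $[\log y_1,\log y_2]$ by $1/\log T$ at each end, and convolve its indicator function with a nonnegative smooth bump of mass one supported in $|v|\le1/\log T$. This gives a majorant and a minorant of the indicator function of the original interval. Let $\psi$ be either one, and put $\hat\psi(\tau)=\int\psi(v)e^{i\tau v}dv$. Then
\begin{align}
\label{psimass}\intt\psi(v)\,dv=\log\frac{y_2}{y_1}+O\Big(\frac1{\log T}\Big).
\end{align}
For every $j\ge0$ we have $\hat\psi(\tau)\ll_j(1+|\tau|)^{-1}(1+|\tau|/\log T)^{-j}$, so that
\begin{align}
\label{psihat}\intt|\hat\psi(\tau)|\,d\tau\ll\log\log T,\qquad\int_{|\tau|>T^\delta}|\hat\psi(\tau)|\,d\tau\ll T^{-1}.
\end{align}
By positivity, (\ref{mainline}) will follow once we prove the same asymptotic for
\begin{align}
I_0=\intt\psi(v)|u(x_0+ie^v)|^2\,dv.
\end{align}
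Finally, fix a smooth function $\omega\ge0$ of mass one supported in $[1,2]$, and put $\omega_\kappa(r)=\kappa^{-1}\omega(r/\kappa)$.

\section{Separating variables}

Write $z=x_0+e^v(\tanh r+i\sech r)$ with $v,r\in\mathbb R$. The hyperbolic metric becomes $dr^2+\cosh^2r\,dv^2$, and $d\mu=\cosh r\,dr\,dv$. Put $f(v,r)=(\cosh r)^{\frac12}u(z)$. The eigenvalue equation reads
\begin{align}
f_{rr}+T^2f+\sech^2r\,\big(f_{vv}-\tfrac14f\big)=0.
\end{align}
The function $f$ is even in $r$, because $u$ is even and has period one. Both ends of the geodesic are cusps, so $f$ and its derivatives decay rapidly as $|v|\to\infty$, uniformly for bounded $r$. Therefore
\begin{align}
\label{sep}\intt f(v,r)e^{itv}\,dv=U(t)w_t(r),\qquad U(t)=\int_0^\infty u(x_0+iy)y^{it}\,\frac{dy}y,
\end{align}
where $w_t$ is the real function determined by
\begin{align}
\label{ode}w_t''+q_tw_t=0,\qquad q_t(r)=T^2-(t^2+\tfrac14)\sech^2r,\qquad w_t(0)=1,\quad w_t'(0)=0.
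\end{align}

Let $s=\frac12+it$. If $x_0=0$, then (\ref{fourier}) and analytic continuation give $U(t)=\frac\rho4\gamma(s)L(s,u)$. If $x_0=\frac12$, then $\lambda(n)$ is replaced by $(-1)^n\lambda(n)$. This multiplies $L(s,u)$ by the bounded factor $1-2(1-\lambda(2)2^{-s}+\chi_D(2)4^{-s})$. In both cases (\ref{stirling}) yields
\begin{align}
\label{ubound}|U(t)|^2\ll\frac{|L(\thalf+it,u)|^2}{\LL\,N(t)}\,e^{-\pi(|t|-T)_+}.
\end{align}

We compare $I_0$ with the mean mass in a thin strip,
\begin{align}
I_\kappa=\intt\intt\psi(v)\omega_\kappa(r)|f(v,r)|^2\,dr\,dv.
\end{align}
Fourier inversion in (\ref{sep}) gives the exact formula
\begin{align}
\label{identity}I_0-2I_\kappa=\frac1{4\pi^2}\intt\intt\hat\psi(t'-t)U(t)\overline{U(t')}\big(1-2J(t,t')\big)\,dt\,dt',
\end{align}
where
\begin{align}
J(t,t')=\intt\omega_\kappa(r)w_t(r)w_{t'}(r)\,dr.
\end{align}

The strip supplies the main term. The function $F(z)=\psi(v)\omega_\kappa(r)$ is supported in a fixed compact set, and $\|F\|_{C^1}\ll\kappa^{-2}=T^{\eta/2}$. We have $I_\kappa=\int F|u|^2d\mu$, so under (A),
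\begin{align}
\label{mainterm}I_\kappa=\frac1V\intt\psi(v)\,dv+O\big(\kappa^2+T^{-\eta/2}\big).
\end{align}
The next three sections provide the estimates needed to bound (\ref{identity}).

\section{The transverse range}

\begin{lemma}\label{half}
If $|t|,|t'|\le T-\Delta$ and $|t-t'|\le T^\delta$, then $J(t,t')=\frac12+O(T^{-\delta})$.
\end{lemma}

\begin{proof}
We have $q_t(0)\gg T^{2-\delta}$. For $0\le r\le2\kappa$,
\begin{align}
q_t(r)=q_t(0)\big(1+O(T^{-9\delta})\big),\qquad q_t'(r)\ll T^2\kappa,\qquad q_t''(r)\ll T^2.
\end{align}
So Lemma \ref{lg} applies on $[0,2\kappa]$, with $\mathcal E\ll T^{-1}$ and $Z(0)=q_t(0)^{\frac14}$. Taking real parts gives
\begin{align}
w_t(r)=\cos\phi_t(r)+O(T^{-\delta}),\qquad\phi_t(r)=\int_0^r\sqrt{q_t}.
\end{align}
The same holds for $t'$. Since $q_t-q_{t'}\ll T^{1+\delta}$, we have $\phi_t-\phi_{t'}\ll\kappa T^{3\delta/2}\ll T^{-\delta}$. Thus
\begin{align}
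J(t,t')=\frac12+\frac12\intt\omega_\kappa(r)\cos(2\phi_t(r))\,dr+O(T^{-\delta}).
\end{align}
One integration by parts bounds the last integral by $O(\kappa^{-1}T^{-1+\delta/2})$, which is admissible.
\end{proof}

\section{The glancing range: the kernel}

When $|t|>T$, the function $w_t$ grows exponentially at first. We must check that this growth never outweighs the decay in (\ref{ubound}), and we cannot afford to lose a logarithm in doing so.

\begin{lemma}\label{kernel}
For all real $t$ we have $J(t,t)\ll e^{\pi(|t|-T)_+}$. If $|t|\ge T+\Delta$, then $J(t,t)\le e^{|t|-T}$.
\end{lemma}

\begin{proof}
We may assume that $t\ge0$, and we write $w=w_t$ and $q=q_t$. Note that $q$ is increasing for $r\ge0$. If $q(0)>0$, then $w^2+(w')^2/q$ has derivative $-q'(w')^2/q^2\le0$. So $|w|\le1$ and $J(t,t)\le1$. From now on let $q(0)=-k^2$ with $k\ge0$, so that
\begin{align}
k^2=t^2+\tfrac14-T^2,\qquad q(r)=\sech^2r\,(T^2\sinh^2r-k^2).
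\end{align}

{\bf Case I.} Suppose that $k\ge16T\kappa$. By (\ref{params}) this includes all $t\ge T+\Delta$. On $[0,2\kappa]$ we have $-k^2\le q\le0$, and hence $1\le w(r)\le\cosh(kr)$. Thus $J(t,t)\le e^{4k\kappa}$. If $t\le2T$, then $t-T\ge k^2/(4T)\ge4k\kappa$. If $t>2T$, then $k<2(t-T)$, and again $4k\kappa\le t-T$. So $J(t,t)\le e^{t-T}$.

{\bf Case II.} Suppose that $k<16T\kappa$. Then $|t-T|\ll T\kappa^2$, and so $N(t)\ll T\kappa$. We read off the size of $w$ at infinity and work inwards. With $s=\frac12+it$, the solution of (\ref{ode}) is
\begin{align}
w(r)=(\cosh r)^s\,{}_2F_1\Big(\frac{s+iT}2,\frac{s-iT}2;\frac12;-\sinh^2r\Big).
\end{align}
By the connection formula \cite[9.132.2]{gr}, as $r\to\infty$ we have $w(r)=\alpha e^{iTr}+\bar\alpha e^{-iTr}+o(1)$, and this may be differentiated. Here
\begin{align}
\alpha=\frac{2^{-iT}\sqrt\pi\,\Gamma(iT)}{\Gamma(\frac{s+iT}2)\Gamma(\frac{1-s+iT}2)},\qquad|\alpha|=\frac{|\Gamma(iT)|}{|\gamma(s)|}.
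\end{align}
By (\ref{stirling}),
\begin{align}
\label{alpha}T|\alpha|^2\ll N(t)e^{\pi(t-T)_+}\ll T\kappa\,e^{\pi(t-T)_+}.
\end{align}

Let $r_1=100\kappa$. For $r\ge r_1$ we have
\begin{align}
q(r)\asymp T^2\min(r,1)^2,\qquad q'(r)\ll T^2\min(r,1)e^{-2r},\qquad q''(r)\ll T^2e^{-2r}.
\end{align}
So Lemma \ref{lg} applies on $[r_1,\infty)$ with $\mathcal E\ll(T\kappa^2)^{-1}\ll1$. As $r\to\infty$ we have $|Z(r)|^2\to4T|\alpha|^2$, and therefore $|Z(r_1)|^2\ll T|\alpha|^2$.

Consider the energy $G=(w')^2+qw^2$. At $r_1$ we have $q'\ll q^{3/2}$, so by (\ref{alpha}),
\begin{align}
G(r_1)\ll q(r_1)^{\frac12}|Z(r_1)|^2\ll T^2\kappa^2e^{\pi(t-T)_+}.
\end{align}
On the other hand $G(0)=-k^2$, and $G'=q'w^2\ge0$ for $r\ge0$. Since $q'\gg T^2\kappa$ on $[\kappa,2\kappa]$, we get
\begin{align}
T^2\kappa\int_\kappa^{2\kappa}w^2\,dr\ll G(r_1)+k^2\ll T^2\kappa^2e^{\pi(t-T)_+}.
\end{align}
This is the required bound for $J(t,t)$.
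\end{proof}

\section{The glancing range: the $L$-function}

The following estimate uses neither (A) nor (B). With $\beta$ as in (\ref{subconvex}), put
\begin{align}
A=\frac6\beta,\qquad P=(\log T)^A.
\end{align}

\begin{proposition}\label{glance}
We have
\begin{align}
\label{glanceline}\int_{||t|-T|\le2\Delta}\frac{|L(\thalf+it,u)|^2}{N(t)}\,dt\ll\frac{e^{S(P)}}{(\log T)^{1-\epsilon}}+\frac{e^{S(T)}}{(\log T)^{10}}.
\end{align}
\end{proposition}

\noindent The proof occupies the rest of this section. Let
\begin{align}
\nu=(\log\log T)^{\frac32},\qquad Q=T^{1/\nu},\qquad Y=T^{\delta/10}.
\end{align}
The letter $a$ will denote a positive integer all of whose prime factors are at most $Q$, and $b$ a positive integer with no such prime factor. Every $n$ is uniquely of the form $ab$, and then $\lambda(n)=\lambda(a)\lambda(b)$.

\subsection{Large and small primes}
By (\ref{cs2}) we have $S(T^2)-S(Q)\ll(\nu\log\nu)^{\frac12}=o(\log\log T)$. Hence
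\begin{align}
\label{bsum}\sum_{b\le T^2}\frac{|\lambda(b)|^2}b\ll(\log T)^\epsilon.
\end{align}
For $p\le Q$ we have $p^{1/\log Q}\le1+2\log p/\log Q$. So Rankin's trick and (\ref{cs1}) give
\begin{align}
\label{atail}\sum_{a>Y}\frac{|\lambda(a)|^2}a\le Y^{-1/\log Q}\sum_a\frac{|\lambda(a)|^2}{a^{1-1/\log Q}}\ll\exp\Big(-\frac{\delta\nu}{10}+S(Q)+O(\nu^{\frac12})\Big)\ll\frac{e^{S(T)}}{(\log T)^{20}}.
\end{align}

\subsection{The exceptional set}
Call $t\in[-3T,3T]$ bad if
\begin{align}
\Big|\sum_{P<p\le Q}\frac{\lambda(p)}{p^{1+it}}\Big|>1,
\end{align}
and let $\mathcal X$ be the set of real numbers within distance $\log T$ of a bad point. We claim that $\mathcal X$ has measure $O(T^\beta)$.

Split the sum into fewer than $\log T$ pieces
\begin{align}
R_M(t)=\sum_{M<p\le\min(2M,Q)}\frac{\lambda(p)}{p^{1+it}},\qquad P\le M<Q.
\end{align}
At a bad point some $|R_M(t)|$ exceeds $1/\log T$. Fix $M$, let $\mathcal T$ be a set of such points at mutual distance at least $1$, and put $j=\lceil\log T/\log M\rceil$. By (\ref{cs2}), the sum of the squared moduli of the coefficients of $R_M$ is at most $M^{-1}\log T$. The corresponding sum for $R_M^j$ is therefore at most $j!(M^{-1}\log T)^j$, and this polynomial is supported on $n\le(2M)^j$. Since $T\le(2M)^j\le T^3$ and $j\le\log T$, the inequality (\ref{discrete}) gives
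\begin{align}
|\mathcal T|\ll(\log T)^{2j+1}(2M)^j\,j!\,\Big(\frac{\log T}M\Big)^j\ll(\log T)^{5j+1}\ll T^{5/A}(\log T)^6.
\end{align}
In the last step we used $j\le1+\log T/(A\log\log T)$. Taking $\mathcal T$ maximal and summing over $M$, we see that $\mathcal X$ has measure $O(T^{5/A}(\log T)^8)$, which proves the claim. By (\ref{subconvex}), the set $\mathcal X$ contributes $O(T^{-\beta})$ to (\ref{glanceline}).

Now put
\begin{align}
\mathcal A(t)=\sum_{a\le Y}\frac{\lambda(a)}{a^{1+it}}.
\end{align}
Without the condition $a\le Y$, this would be the Euler product of $L(1+it,u)$ over $p\le Q$. If $t\in[-3T,3T]$ is not bad, then the squared modulus of that product is
\begin{align}
\ll\exp\Big(2\sum_{p\le P}\frac{|\lambda(p)|}p\Big)\ll e^{S(P)}\log P,
\end{align}
because $2|\lambda(p)|\le|\lambda(p)|^2+1$. We bound the terms with $a>Y$ by the Cauchy--Schwarz inequality, (\ref{atail}) and $\sum_aa^{-1}\ll\log T$. Thus for $|t|\le2T$ with $t\notin\mathcal X$, and for $|\tau|\le\log T$,
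\begin{align}
\label{abound}|\mathcal A(t+\tau)|^2\ll e^{S(P)}\log\log T+\frac{e^{S(T)}}{(\log T)^{19}}.
\end{align}

\subsection{Splitting the sum}
Cover the range of integration in (\ref{glanceline}) by $O(1)$ sets of the form
\begin{align}
\mathcal H=\{t:\ H\le1+|t\mp T|\le HY\},\qquad1\le H\ll\Delta.
\end{align}
Each lies in an interval of length $2HY$ inside $[-2T,2T]$. On $\mathcal H$ we have
\begin{align}
\label{nlower}N(t)\gg(TH)^{\frac12}\gg HY^5.
\end{align}
Define the disjoint sets
\begin{align}
\mathcal N_1&=\{ab:\ a\le Y,\ HY^3<b\le T^2\},\\
\mathcal N_2&=\{n:\ n\le HY^4\}\setminus\mathcal N_1,\\
\mathcal N_3&=\{n:\ HY^4<n\le T^2\}\setminus\mathcal N_1.
\end{align}
Their union contains every $n\le T^2$, so the remaining terms of (\ref{afe}) are negligible. It suffices to bound, for $m=1,2,3$,
\begin{align}
\Sigma_m=\int_{\mathcal H\setminus\mathcal X}\Big|\sum_{n\in\mathcal N_m}\frac{\lambda(n)}{n^{\frac12+it}}W_t(n)\Big|^2\frac{dt}{N(t)}.
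\end{align}

For $\Sigma_2$ we use (\ref{piece}) with $\sigma=\epsilon$. By (\ref{mvt}), (\ref{rs}) and (\ref{nlower}),
\begin{align}
\Sigma_2\ll T^\epsilon\,\frac{HY^4}{HY^5}\,e^{S(T)}\ll\frac{e^{S(T)}}{(\log T)^{10}}.
\end{align}

For $\Sigma_3$ we use (\ref{piece}) with $\sigma=\frac12$, which cancels the factor $N(t)^{-1}$. Every $n=ab$ in $\mathcal N_3$ has $a>Y$, since otherwise $b>HY^3$ and $n$ would lie in $\mathcal N_1$. By (\ref{mvt}), (\ref{bsum}) and (\ref{atail}),
\begin{align}
\Sigma_3\ll\sum_{n\in\mathcal N_3}(HY+n)\frac{|\lambda(n)|^2}{n^2}\ll\sum_{a>Y}\frac{|\lambda(a)|^2}a\sum_{b\le T^2}\frac{|\lambda(b)|^2}b\ll\frac{e^{S(T)}}{(\log T)^{10}}.
\end{align}

For $\Sigma_1$ we again take $\sigma=\frac12$. The Dirichlet polynomial now factors, and we get
\begin{align}
\Sigma_1\ll\intt\int_{\mathcal H\setminus\mathcal X}|\mathcal A(t+\tau)\mathcal B(t+\tau)|^2\,dt\;e^{-\tau^2/2}\,d\tau,\qquad\mathcal B(t)=\sum_{HY^3<b\le T^2}\frac{\lambda(b)}{b^{1+it}}.
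\end{align}
The range $|\tau|>\log T$ contributes $O(T^{-100})$ by trivial estimates. In the remaining range we bound $\mathcal A$ by (\ref{abound}). Since $Y^2\ge Q^3$, Lemma \ref{sifted} applies to $\mathcal B$ with $K=HY$. Together with (\ref{bsum}) it gives
\begin{align}
\int_{\mathcal H}|\mathcal B(t+\tau)|^2\,dt\ll\frac1{\log Q}\sum_{b\le T^2}\frac{|\lambda(b)|^2}b\ll(\log T)^{-1+\epsilon}.
\end{align}
Hence $\Sigma_1$ is bounded by the right side of (\ref{glanceline}), and Proposition \ref{glance} follows.

\section{Proofs of the theorems}

\subsection{The criterion}
Assume (A) and (B). We apply Lemma \ref{euler} at $x=\exp((\log T)^{\theta+\epsilon})$, which exceeds $P$, and at $x=T$. This gives
\begin{align}
\label{useB}e^{S(P)}\ll\LL(\log T)^{\theta+\epsilon},\qquad1\le e^{S(T)}\ll\LL\log T.
\end{align}
Put $h(t)=|U(t)|^2(1+J(t,t))$. By (\ref{ubound}) and Lemma \ref{kernel},
\begin{align}
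h(t)\ll\frac{|L(\thalf+it,u)|^2}{\LL\,N(t)}
\end{align}
for all $t$, with a further factor $e^{-(|t|-T)}$ when $|t|\ge T+\Delta$. By (\ref{subconvex}) and (\ref{useB}), the integral of $h$ over the latter range is negligible. So (\ref{crude}), Proposition \ref{glance} and (\ref{useB}) yield
\begin{align}
\label{hbounds}\intt h(t)\,dt\ll T^\epsilon,\qquad\int_{|t|\ge T-2\Delta}h(t)\,dt\ll(\log T)^{\theta-1+\epsilon}.
\end{align}

Since $J(t,t')^2\le J(t,t)J(t',t')$, we have
\begin{align}
\big|U(t)U(t')\big(1-2J(t,t')\big)\big|\le h(t)+h(t').
\end{align}
We divide the integral in (\ref{identity}) into three regions, and use (\ref{psihat}) and (\ref{hbounds}) in each. The region $|t-t'|>T^\delta$ contributes $O(T^{-1+\epsilon})$. The region where $|t-t'|\le T^\delta$ and $|t|,|t'|\le T-\Delta$ contributes $O(T^{-\delta+\epsilon})$, by Lemma \ref{half}. In what remains both $|t|$ and $|t'|$ are at least $T-2\Delta$, and the contribution is $O((\log T)^{\theta-1+\epsilon})$. Combining this with (\ref{mainterm}) and (\ref{psimass}), we obtain
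\begin{align}
I_0=\frac2V\log\frac{y_2}{y_1}+O\big((\log T)^{\theta-1+\epsilon}\big).
\end{align}
By Section \ref{test}, this proves Theorem \ref{criterion}.

\subsection{Averages over balls}
It remains to verify (A) and (B) for the two families. Let $m_R(z)$ be the mean of $|u|^2$ over the ball in $\mathbb H$ with centre $z$ and radius $R\le1$. Averaging over balls is a symmetric operation, and it changes $F$ by $O(R\|F\|_{C^1})$. Hence
\begin{align}
\int_{\mathbb H}F|u|^2\,d\mu=\int_{\mathbb H}Fm_R\,d\mu+O_{\mathcal K}(R\|F\|_{C^1}).
\end{align}
So (A) holds provided that, for some $R\le T^{-\eta}$,
\begin{align}
\label{balls}\int_{\mathcal K}|m_R-V^{-1}|\,d\mu\ll_{\mathcal K}T^{-\eta}.
\end{align}

\subsection{Dihedral forms}
Humphries and Khan \cite[Theorem 1.7]{hk} prove for dihedral newforms that, with $R=T^{-\frac12}$,
\begin{align}
\int_{\Gamma_0(D)\backslash\mathbb H}(m_R-V^{-1})^2\,d\mu\ll T^{-c}
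\end{align}
for some $c>0$. By the Cauchy--Schwarz inequality this gives (\ref{balls}) for some $\eta>0$.

For (B) we use (\ref{factor}). The character $\xi^2$ has infinite order, fixed modulus and archimedean frequency $\asymp T$. Coleman's zero-free region \cite{col}, which was applied to dihedral forms in \cite{hua1}, shows that $L(s,\xi^2)\ne0$ for
\begin{align}
\Re s\ge1-c_D(\log T)^{-\frac23}(\log\log T)^{-\frac13},\qquad|\Im s|\le T,
\end{align}
where $c_D>0$. For the fixed function $L(s,\chi_D)$, the classical zero-free region is wider than this when $|\Im s|\le(\log T)^2$. So (B) holds with $\theta=\frac23+\epsilon$ for large $T$, and Theorem \ref{dihedral} follows.

\subsection{Forms of level one}
Let $X\le T\le2X$. Distinct forms of level one have distinct adjoint lifts. Indeed, by \cite{ram} two forms with the same lift are twists of one another, and here the twisting character would be unramified at every prime. We use two results of Humphries and Thorner.

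First, \cite[Lemma 3.1]{ht} implies that the cuspidal $L$-functions on $\mathrm{GL}(3)$ of analytic conductor $O(X^2)$ have altogether $O(X^{2\epsilon})$ zeros with $\Re s\ge1-\frac\epsilon{150}$ and $|\Im s|\le X^{\frac16}$. So for large $X$, property (B) holds with $\theta=\epsilon$ for all but $O(X^{2\epsilon})$ forms.

Second, \cite[Theorem 2.1]{ht} shows that with $c=2\epsilon/10^{12}$, all but $O(X^{2\epsilon})$ forms satisfy
\begin{align}
\label{disc}\Big|\int_B|u|^2\,d\mu-\frac3\pi\mu(B)\Big|\le T^{-c}
\end{align}
for every ball $B$ that injects into $\mathrm{SL}_2(\mathbb Z)\backslash\mathbb H$. Take $R=T^{-c/3}$. If $z\in\mathcal K$ has distance at least $2R$ from every elliptic point, then for large $T$ the ball of radius $R$ about $z$ injects. So $m_R(z)=\frac3\pi+O(T^{-c/3})$.

The integral of $m_R$ over the other $z\in\mathcal K$ is at most the mass of $u$ in $O_{\mathcal K}(1)$ balls of radius $3R$ about elliptic points. Split such a ball into a central ball of radius $T^{-1}$ and $O(\log T)$ dyadic annuli. The central ball has mass $O(T^{-1})$, by the standard local bound $u\ll T^{\frac12}$. Each annulus is covered by $O(1)$ balls of radius $O(R)$ that inject, and so has mass $O(R^2+T^{-c})$ by (\ref{disc}). This proves (\ref{balls}) with $\eta=c/3$.

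Summing the exceptions over dyadic $X$ and renaming $\epsilon$, we obtain Theorem \ref{levelone}.

\end{document}
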